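\documentclass[10pt]{amsart}
\usepackage[totalwidth=440pt, totalheight=640pt]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\oQQ}{\overline{\QQ}}
\newcommand{\oC}{\overline{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\UR}{\mathrm{UR}}
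\newcommand{\MT}{\mathrm{MT}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Xic}{\Xi^{\mathrm{cst}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Families of 1-motives]
{Mumford-Tate groups in families of 1-motives and the Zilber-Pink conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G10, 11G18, 11G50, 14K15}

\keywords{1-motives, Mumford-Tate group, unipotent radical, Poincar\'e biextension, Zilber-Pink conjecture, Ribet sections}

\begin{abstract}
The unipotent radical of the Mumford-Tate group of a 1-motive is described by a semi-abelian variety. Consider any family of 1-motives over a curve defined over $\oQQ$. Among the fibres whose abelian part has no additional endomorphism, we prove that only finitely many lose two or more dimensions of this semi-abelian variety. We then obtain the Zilber-Pink conjecture for curves over $\oQQ$ in the mixed Shimura varieties of 1-motives, with lattice and torus of any rank, when the abelian part is constant or is an elliptic curve. In the same cases, Ribet sections are the only obstruction to Pink's conjecture for sections of semi-abelian schemes over curves.
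\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be a smooth irreducible curve over $\oQQ\subset\CC$ and let $M=[\ZZ^n\to G]$ be a 1-motive over $C$, with $G$ an extension of an abelian scheme $A$ by $\GG_m^s$. Such a family amounts to sections
\begin{equation}\label{eq:PQ}
P_1,\dots,P_n\in A(C),\qquad Q_1,\dots,Q_s\in A^*(C)
\end{equation}
of $A$ and of its dual, together with $ns$ sections
\begin{equation}\label{eq:R}
R_{i,k}\in\cP_{P_i,Q_k}
\end{equation}
of the Poincar\'e biextension $\cP$. Each $x\in C(\oQQ)$ gives a 1-motive $M_x$ over $\oQQ$. Grothendieck's period conjecture asserts that the transcendence degree of its periods is the dimension of its Mumford-Tate group $\MT(M_x)$.

For a single 1-motive, the unipotent radical $\UR(M)$ of this group is well understood. Bertolin \cite{B03} (see also Jossen \cite{J}) attaches to $M$ an extension of an abelian variety $B$ by a torus $Z(1)$, and
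\begin{equation}\label{eq:dimUR}
\dim\UR(M)=2\dim B+\dim Z(1).
\end{equation}
Bertolin and Philippon \cite{BP} compute both terms from the relations between the points \eqref{eq:PQ} and \eqref{eq:R}. We put
\[
\delta(M)=\dim B+\dim Z(1).
\]
This is the contribution of $\UR(M)$ to the dimension of the smallest special subvariety through $M$ in the moduli space of 1-motives. For a family, $\delta(M)$ refers to the geometric generic fibre.

Our aim is to find how often these relations occur when $x$ varies. Call $x$ \emph{exceptional} if $\End(A_x)\otimes\QQ$ is larger than the endomorphism algebra of the geometric generic fibre of $A$. In Theorem \ref{thm:main} we prove, with no assumption on $M$, that
\begin{equation}\label{eq:main}
\delta(M_x)\geq\delta(M)-1\quad\text{for all but finitely many non-exceptional }x\in C(\oQQ).
\end{equation}
If $A$ is isogenous to a power of a non-isotrivial elliptic scheme, we prove moreover that $\delta(M_x)=\delta(M)$ for all but finitely many exceptional $x$. The bound \eqref{eq:main} is sharp already for $[\ZZ\to\GG_m]$, since a non-constant function on $C$ takes infinitely many values which are roots of unity. Two consequences are drawn in Section \ref{sec:ZP}.
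\begin{itemize}
\item The Zilber-Pink conjecture \cite[Conjecture 1.3]{Pink} holds for every curve over $\oQQ$ in a mixed Shimura variety of 1-motives, provided that the abelian part is constant along the curve or has dimension one (Corollary \ref{cor:ZP}). The ranks $n$ and $s$ are arbitrary.
\item Pink also predicted that a section of a semi-abelian scheme which lies in no proper subgroup scheme meets the subgroups of codimension $\geq2$ of the fibres only finitely often. Bertrand \cite{Br11} disproved this by means of Ribet sections (see also \cite{BE}). In the two cases above there is no other obstruction, and for general $A$ the same is true away from the exceptional fibres (Corollary \ref{cor:Pink}).
\end{itemize}

A fibre can lose two dimensions in three ways. If both are lost by $B$, finiteness is a theorem of Barroero and Capuano \cite{BC20}, due to Habegger and Pila \cite{HP} for constant $A$. If both are lost by $Z(1)$, it is a theorem of Maurin \cite{Mau}. We use these results as they stand. Our contribution is the \emph{mixed} case, where $B$ and $Z(1)$ both decrease. It was known for products of a power of an elliptic scheme and a torus (Barroero and Capuano \cite{BC17}), for a fixed semi-abelian variety (Barroero, K\"uhne and Schmidt \cite{BKS}), and for $n=s=1$ over a fixed elliptic curve with complex multiplication (Bertrand and Schmidt \cite{BS}). Bertrand, Masser, Pillay and Zannier \cite{BMPZ} treated torsion points on semi-abelian surfaces, and deduced special cases of the Zilber-Pink conjecture for curves in the four-dimensional moduli space with $n=s=\dim A=1$. Torsion points on general semi-abelian schemes are the subject of a recent preprint of Nguyen-Dang \cite{ND}.

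We follow the point counting strategy of Pila, Masser and Zannier \cite{PZ,MZ}, in the form of \cite{HP}. The main difficulty is to control the height of $x$. When the points $P_i$ and $Q_k$ move together, the ambient space is a torus torsor with non-zero Chern classes and not a group. Furthermore, some of the points may be constant, and then specialization theorems give no bound. In Section \ref{sec:height} we attach a divisor on the completed curve to the multiplicative relation satisfied at $x$. If this divisor is zero, an inequality between Hermitian forms bounds the height. If it is not, $x$ is integral with respect to a point at infinity, while the elliptic relation keeps $x$ away from that point. This use of linear forms in elliptic logarithms is borrowed from the theory of integral points, compare Baker, Ih and Rumely \cite{BIR}.

We do not treat the exceptional fibres of a general abelian scheme, a problem which contains the Zilber-Pink conjecture for curves in $\cA_g$. Nor do we prove any case of the period conjecture. On the latter, far-reaching results were announced by OpenAI in December 2026 (\cite{OAI}, as reported in \cite{Li}); nothing here depends on them. Whenever the period conjecture holds for the fibres, \eqref{eq:main} says that the transcendence degree of the periods of $M_x$ is at least $\dim\MT(M)-2$ for all but finitely many non-exceptional $x$.

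\section{Notations}\label{sec:notation}

\subsection{Abelian varieties}\label{sub:ab}
Let $k$ be an algebraically closed field of characteristic zero. Line bundles on abelian varieties and abelian schemes are rigidified along the zero section, so that isomorphisms between them are unique. We call a line bundle \emph{even} if it is the square of a symmetric one.

Let $L$ be even and let $r$ be a non-zero vector in its fibre at a point $b$. For $N\geq1$ the isomorphism $[N]^*L\cong L^{N^2}$ turns $r^{\otimes N^2}$ into a vector $r^{[N]}$ in the fibre at $Nb$. If the restriction of $L$ to an abelian subvariety is algebraically equivalent to zero, then it is trivial. If this subvariety contains $Nb$, the vector $r^{[N]}$ thus becomes a number
\[
\val_N(r)\in k^\times .
\]
Since $\val_{NN'}(r)=\val_N(r)^{N'^2}$, the property of being a root of unity does not depend on $N$. When it holds, we say that $r$ is \emph{torsion} on the subvariety.

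\subsection{1-motives}\label{sub:mot}
Let $M$ be a 1-motive over $k$, given by points $P_i,Q_k,R_{i,k}$ as in \cite[10.2]{D74}. Put $b=(P_1,\dots,P_n,Q_1,\dots,Q_s)\in A^n\times A^{*s}$ and $\Xi=\ZZ^{ns}$. Let $\cP_{i,k}$ be the pull-back of the Poincar\'e bundle by the projection onto the $i$-th factor $A$ and the $k$-th factor $A^*$. For $\chi\in\Xi$ set
\[
L_\chi=\bigotimes_{i,k}\cP_{i,k}^{\,2\chi_{i,k}},\qquad r_\chi=\bigotimes_{i,k}R_{i,k}^{\,2\chi_{i,k}} .
\]
So $L_\chi$ is even and $r_\chi$ lies above $b$. The abelian variety $B=B(M)$ is the smallest abelian subvariety containing $Nb$ for some $N\geq1$. Consider the saturated subgroups
\[
\Xi'=\{\chi\in\Xi:\ L_\chi|_B\text{ is trivial}\},\qquad
\Xi''=\{\chi\in\Xi':\ r_\chi\text{ is torsion on }B\}.
\]
By \cite[\S 3.1, Theorems 4.2 and 4.7]{BP}, $\Xi'$ is the group of equations of the sub-torus $Z'(1)$ generated by the Lie bracket, and $\Xi''$ is the group of equations of $Z(1)\subset\GG_m^{ns}$. Hence
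\begin{equation}\label{eq:delta}
\delta(M)=\dim B+ns-\rk\Xi''.
\end{equation}

\subsection{Heights}
Let $\oC$ be the smooth completion of $C$ and $\Sigma=\oC\setminus C$. Our finiteness statements are not affected if we remove finitely many points from $C$ or pass to a finite cover, and we do so freely. We fix a number field $K\subset\CC$ over which the objects under study are defined, including their endomorphisms and the points of $\Sigma$. The letter $c$ stands for constants $\geq1$ which depend only on these objects and may change from one occurrence to the next.

For $x\in C(\oQQ)$ let $D=D(x)=[K(x):K]$, and let $h=h(x)\geq2$ be a Weil height attached to a divisor of degree one. The absolute values $|\cdot|_v$ of $K(x)$ extend the usual ones of $\QQ$, and $d_v=[K(x)_v:\QQ_v]/[K(x):\QQ]$. For $\sigma\in\Sigma$ we fix a Weil function $\lambda_{\sigma,v}\geq0$ of the ample divisor $\sigma$. Then
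\begin{equation}\label{eq:weil}
c^{-1}h(x)-c\ \leq\ \sum_v d_v\lambda_{\sigma,v}(x)\ \leq\ c\,h(x).
\end{equation}
On a free $\ZZ$-module of finite rank, $|\cdot|$ is the maximum norm in a fixed basis. We write $\ee(z)=e^{2\mathrm i\pi z}$.

\section{Degeneracies of the unipotent radical along a curve}\label{sec:deg}

\subsection{Statement of the results}

\begin{theorem}\label{thm:main}
Let $M$ be a 1-motive over a smooth irreducible curve $C$ over $\oQQ$, with abelian part $A$.
\begin{enumerate}
\item There are only finitely many non-exceptional $x\in C(\oQQ)$ with $\delta(M_x)\leq\delta(M)-2$.
\item If $A$ is isogenous to a power of a non-isotrivial elliptic scheme, there are only finitely many exceptional $x\in C(\oQQ)$ with $\delta(M_x)<\delta(M)$.
\end{enumerate}
\end{theorem}

It is convenient to keep from $M$ only the objects which appear in \eqref{eq:delta}.

\begin{definition}
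A \emph{datum} over $C$ consists of
\begin{itemize}
\item an abelian scheme $B$ over $C$ and a section $b$ such that no proper abelian subscheme contains $Nb$ for any $N\geq1$, even after a finite base change;
\item a free $\ZZ$-module $\Xi$ of finite rank and, for $\chi\in\Xi$, an even bundle $L_\chi$ on $B$ and a nowhere vanishing section $r_\chi$ of $b^*L_\chi$, obtained by tensor products from those attached to a basis of $\Xi$.
\end{itemize}
\end{definition}

We assume that all endomorphisms of the geometric generic fibre of $B$ are defined over $C$. Let $\Xi'$ be the group of $\chi$ such that $L_\chi$ is trivial. For these $\chi$ the section $r_\chi$ is a unit $f_\chi$ on $C$. Let $\Xi''\subset\Xi'$ be the subgroup where $f_\chi$ is a root of unity.

For $x\in C(\oQQ)$ let $B(x)$ be the smallest abelian subscheme of $B$ whose fibre at $x$ contains $Nb(x)$ for some $N\geq1$. An even bundle is trivial on $B(x)$ as soon as it is trivial on one fibre. Let $\Xi''(x)\supset\Xi''$ be the group of $\chi$ such that $L_\chi$ is trivial on $B(x)$ and $r_\chi(x)$ is torsion on it. All these subgroups of $\Xi$ are saturated. The \emph{defect} of $x$ is
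\[
\df(x)=\big(\dim B-\dim B(x)\big)+\big(\rk\Xi''(x)-\rk\Xi''\big).
\]
Neither term changes if $(b,r_\chi)$ is replaced by $(Nb,r_\chi^{[N]})$, or if the datum is pulled back by an isogeny through which $b$ factors. We may therefore replace $B$ by any isogenous abelian scheme.

\begin{theorem}\label{thm:datum}
For any datum over $C$, one has $\df(x)\leq1$ for all but finitely many $x\in C(\oQQ)$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{thm:datum} implies Theorem \ref{thm:main} (1)]
After a finite base change, the abelian variety $B(M)$ of the generic fibre extends to an abelian subscheme $B$ of $A^n\times A^{*s}$. Replacing $b$ by a multiple, we get a datum from Subsection \ref{sub:mot}. Let $x$ be non-exceptional. Every abelian subvariety of $B_x$ is the image of an endomorphism, and hence the fibre of an abelian subscheme. So $B(M_x)$ is the fibre of $B(x)$, and $\delta(M)-\delta(M_x)=\df(x)$ by \eqref{eq:delta}.
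\end{proof}

\subsection{Degeneracies of $B$ alone or of $Z(1)$ alone}
We begin the proof of Theorem \ref{thm:datum} by sorting the points with $\df(x)\geq2$ according to the codimension of $B(x)$ in $B$.

If this codimension is at least $2$, we apply \cite[Theorem 1.1]{BC20}: \emph{a curve in an abelian scheme over a curve, all defined over $\oQQ$, which is not contained in a proper subgroup scheme even after a finite base change, meets the union of the flat subgroup schemes of codimension $\geq2$ in a finite set.}

If $B(x)=B$, then $\Xi''(x)$ is the group of $\chi\in\Xi'$ such that $f_\chi(x)$ is a root of unity. The units attached to a basis of a complement of $\Xi''$ in $\Xi'$ are multiplicatively independent. We apply \cite{Mau}: \emph{multiplicatively independent functions on a curve over $\oQQ$ satisfy two independent multiplicative relations at only finitely many points.}

\subsection{Mixed degeneracies}\label{sub:mixed}
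There remain the points where $B(x)$ has codimension one and $\Xi''(x)\neq\Xi''$. Then $B/B(x)$ is isogenous to one of the finitely many elliptic factors of $B$. Fix such a factor $E$. Up to isogeny $B=E^m\times A'$ with $\Hom(A',E)=0$, and $B(x)\supset A'$. Every $\chi\in\Xi''(x)$ belongs to the group $\Xi_E\supset\Xi'$ of those $\chi$ for which $L_\chi$ is trivial on $A'$. Since $\NS(B)=\NS(E^m)\oplus\NS(A')$, the bundles $L_\chi$ with $\chi\in\Xi_E$ come from $E^m$. Replacing $(B,\Xi)$ by $(E^m,\Xi_E)$, we may assume that
\[
B=E^m,\qquad b=(b_1,\dots,b_m)\text{ with $b_1,\dots,b_m$ linearly independent over }\End(E).
\]
For a non-zero $\varphi\in\Hom(E^m,E)$ let $B_\varphi$ be the identity component of $\ker\varphi$. Theorem \ref{thm:datum} is now reduced to the following statement, which is proved in Section \ref{sec:count}.

\begin{proposition}\label{prop:mixed}
Let $\cX$ be the set of $x\in C(\oQQ)$ such that $B(x)=B_\varphi$ for some non-zero $\varphi$ and $\Xi''(x)\neq\Xi''$. Then $\cX$ is finite.
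\end{proposition}

If $x\in\cX$, then $B(x)=B_\varphi$ for \emph{every} non-zero $\varphi$ with $\varphi b(x)=0$, by minimality of $B(x)$. After a finite base change we are in one of two cases. In each of them we define a saturated subgroup $\Xic\subset\Xi$ of \emph{constant characters}.

\medskip
\textbf{Case I: $E$ is constant.} Up to isogeny we may write $B=B'\times B_0$ and $b=(b',b_0)$, where $B'=E^{m'}$, the coordinates of $b'$ are independent over $\End(E)$ modulo constants, and $b_0$ is constant. The map $b'$ extends to $\oC$ and induces a surjection from the Jacobian of $\oC$ onto $B'$. The multiples of $b_0$ are Zariski dense in $B_0$. Write $\varphi=\varphi'+\varphi_0$ accordingly. If $\varphi\neq0$ and $\varphi b(x)=0$, then $\varphi'\neq0$.

Let $\CC^m=V'\oplus V_0$ be the Lie algebra of $B'\times B_0$. We also view $\varphi$ as a linear form on $\CC^m$. The bundle $L_\chi$ is constant over $C$, and its Chern class is a Hermitian form $H_\chi$ on $\CC^m$. Denote by $H'_\chi$ and $H^\times_\chi$ the restrictions of $H_\chi$ to $V'\times V'$ and $V'\times V_0$. As a rational section of $b^*L_\chi$ on $\oC$, the section $r_\chi$ has a divisor $\dv r_\chi=\sum_{\sigma\in\Sigma}\ord_\sigma(r_\chi)\,\sigma$. Put
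\[
\Xic=\{\chi\in\Xi:\ H'_\chi=0\text{ and }\dv r_\chi=0\}.
\]

\textbf{Case II: $E$ is not isotrivial.} Then $\End(E)=\ZZ$, and $L_\chi$ is a product of powers of the pull-backs of $\cO(2(0))$ by the maps $z\mapsto z_j$ and $z\mapsto z_j+z_k$. Its class is an integral quadratic form $q_\chi$, normalized so that $\cO(2(0))$ corresponds to $z^2$. Put
\[
\Xic=\{\chi\in\Xi':\ f_\chi\text{ is constant}\}.
\]

\begin{lemma}\label{lem:cst}
\begin{enumerate}
\item In Case I, if $\chi\in\Xic$, then $H^\times_\chi=0$. So $L_\chi$ comes from $B_0$ and $r_\chi$ is constant.
\item In both cases, $\Xi''(x)\cap\Xic=\Xi''$ for every $x\in\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $H_\chi^\times$ defines a homomorphism $\theta:B_0\to\mathrm{Pic}^0(B')$. As $H'_\chi=0$, the restriction of $L_\chi$ to $B'\times\{b_0\}$ is $\theta(b_0)$. Its pull-back to $\oC$ is trivial, because $\dv r_\chi=0$. The map $\mathrm{Pic}^0(B')\to\mathrm{Pic}^0(\oC)$ has finite kernel, so $\theta(b_0)$ is torsion, and $\theta=0$ by density. Thus $r_\chi$ is a section without zeros or poles of a constant line bundle on $\oC$.

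(2) Let $\chi\in\Xi''(x)\cap\Xic$ and $B(x)=B_\varphi$. In Case I the form $H_\chi$ factors through $V_0$ and vanishes on the hyperplane $\varphi=0$. This hyperplane projects onto $V_0$ since $\varphi'\neq0$, so $H_\chi=0$. In both cases, then, $\chi\in\Xi'$ and $f_\chi$ is constant. Its value at $x$ is a root of unity, so $\chi\in\Xi''$. The other inclusion is clear.
\end{proof}

\section{Study of the height of the mixed degeneracies}\label{sec:height}

We keep the notations of Subsection \ref{sub:mixed}. The goal of this section is the following estimate.

\begin{proposition}\label{prop:height}
Let $x\in\cX$. Then $h(x)\leq c\,(\log 3D(x))^c$ in Case I, and $h(x)\leq c$ in Case II.
\end{proposition}

\subsection{Relations with small coefficients}
A symmetric line bundle on an abelian variety over a number field has a canonical metric $\|\cdot\|_v$ at each place. These metrics are compatible with tensor products and with pull-backs by homomorphisms, and they are trivial on the trivial bundle \cite[\S 9.5]{BG}. Put $\ell_{\chi,v}(x)=-\log\|r_\chi(x)\|_v$, which is additive in $\chi$. Whenever $\val_N(r_\chi(x))$ is defined, it belongs to $K(x)$ and
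\begin{equation}\label{eq:valmetric}
-\log|\val_N(r_\chi(x))|_v=N^2\,\ell_{\chi,v}(x).
\end{equation}

In Case I the functions $\ell_{\chi,v}$ form a Weil function of $\dv r_\chi$ on $\oC$. Apply this to a basis of $\Xi$. We find a finite set $S$ of places of $\QQ$, containing the infinite one, such that for all $\chi$, all $x$ and all $v$ not above $S$
\begin{equation}\label{eq:good}
\ell_{\chi,v}(x)=\sum_{\sigma\in\Sigma}\ord_\sigma(r_\chi)\,\lambda_{\sigma,v}(x),\quad\text{and at most one of the $\lambda_{\sigma,v}(x)$ is non-zero.}
\end{equation}
Above $S$ the equality holds up to an error at most $c|\chi|$.

\begin{lemma}\label{lem:metric}
For all $\chi\in\Xi$ and $x\in C(\oQQ)$ one has $\sum_vd_v|\ell_{\chi,v}(x)|\leq c\,|\chi|\,h(x)$.
\end{lemma}

\begin{proof}
By additivity we may fix $\chi$ in a basis of $\Xi$. In Case I use \eqref{eq:good} and \eqref{eq:weil}.

In Case II we may assume that $E$ has an equation $Y^2=X^3+\alpha X+\beta$ over $C$ with invertible discriminant $\Delta$, and that the sections $b_j$ and $b_j+b_k$ avoid the origin. Up to a unit on $C$, the section $r_\chi$ is a product of powers of the values, along these sections, of the section $1$ of $\cO(2(0))$. Duplication acts on $X$ by two quartic forms whose resultant is a constant multiple of $\Delta^2$. Tate's telescoping series therefore gives, for a point $P\neq0$ of $E_x$,
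\[
\big|\log\|1(P)\|_v+\log^+|X(P)|_v\big|\leq c\log^+\max\big(|\alpha(x)|_v,|\beta(x)|_v,|\Delta(x)|_v^{-1}\big)+c_v ,
\]
with $c_v$ bounded, and zero at finite places not dividing $6$. Summing over $v$, we get heights of values at $x$ of finitely many rational functions.
\end{proof}

We use the following estimate. It combines Masser's bound for relations \cite{Ma88} with the polynomial bounds for torsion and for heights of non-torsion points, which are classical for $\GG_m$ and are given for elliptic curves by \cite{Ma89} and \cite[Th\'eor\`eme 1.2]{Da97}.

\medskip
\noindent\textbf{(Rel)} \emph{Let $H\geq2$ and let $k$ be a number field of degree $d$. Let $\Gamma$ be $\GG_m$, or an elliptic curve over $k$ whose $j$-invariant has height at most $H$. If $\gamma_1,\dots,\gamma_l\in\Gamma(k)$ have canonical height at most $H$, their group of relations in $\ZZ^l$ is generated by vectors of norm at most $(dH)^{\kappa}$, where $\kappa$ depends only on $l$.}
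\medskip

For a non-zero $\varphi=(\varphi_1,\dots,\varphi_m)$, let $j$ be the first index with $\varphi_j\neq0$ and put $N(\varphi)=\deg\varphi_j\leq c|\varphi|^2$. Let $\hat\varphi:E\to E^m$ be the isogeny dual to $\varphi_j$, followed by the inclusion of the $j$-th factor. Then $\varphi\hat\varphi=N(\varphi)$, and $B_\varphi$ is the image of the endomorphism $\iota_\varphi=N(\varphi)-\hat\varphi\varphi$ of $E^m$. In particular $\varphi b(x)=0$ implies $N(\varphi)b(x)\in B_\varphi$.

\begin{lemma}\label{lem:small}
For $x\in\cX$ there are $\varphi\neq0$ and $\chi\in\Xi\setminus\Xic$, with $|\varphi|,|\chi|\leq (Dh)^c$, such that
\begin{equation}\label{eq:relations}
\varphi b(x)=0,\qquad L_\chi\text{ is trivial on }B_\varphi,\qquad\val_{N(\varphi)}(r_\chi(x))=1 .
\end{equation}
The conjugates of $x$ over $K$ satisfy \eqref{eq:relations} with the same $\varphi$ and $\chi$.
\end{lemma}

\begin{proof}
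The images of $b(x)$ under a $\ZZ$-basis of $\Hom(E^m,E)$ are linearly dependent. Their heights, and that of $j(E_x)$, are at most $ch$. So (Rel) provides $\varphi$, and $B(x)=B_\varphi$.

The bundle $L_\chi$ is trivial on $B_\varphi$ if and only if $\iota_\varphi^*L_\chi$ vanishes in $\NS(E^m)$. This is a linear system in $\chi$ with integer coefficients of size at most $c|\varphi|^4$. By Cramer's rule its rational solutions have a basis of integral vectors $\chi^{(1)},\dots,\chi^{(l)}$ of norm at most $(Dh)^c$. By \eqref{eq:valmetric} and Lemma \ref{lem:metric}, the numbers $\val_{N(\varphi)}(r_{\chi^{(i)}}(x))\in K(x)^\times$ have height at most $(Dh)^c$.

The multiplicative relations between these numbers correspond to a subgroup of finite index of $\Xi''(x)$. By (Rel) this subgroup has generators of norm at most $(Dh)^c$. Since $\Xi''$ is saturated and differs from $\Xi''(x)$, one generator $\chi$ lies outside $\Xi''$, hence outside $\Xic$ by Lemma \ref{lem:cst} (2). The last assertion holds because rigidified trivializations are unique.
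\end{proof}

\subsection{Characters with zero divisor}

\begin{lemma}\label{lem:zerodiv}
In Case I, let $x$ satisfy \eqref{eq:relations} with $\varphi\neq0$, $\chi\notin\Xic$ and $\dv r_\chi=0$. Then $h(x)\leq c$.
\end{lemma}

\begin{proof}
Give the dual of $V'$ the Hermitian product
\[
\langle\alpha,\beta\rangle=\frac{\mathrm i}2\int_{\oC(\CC)}b'^*d\alpha\wedge\overline{b'^*d\beta}.
\]
It is positive definite, since $b'^*$ is injective on holomorphic 1-forms. Give the dual of $V_0$ any Hermitian product, and write $\|\cdot\|$ for the induced norms on linear and sesquilinear forms.

Let $\Xi_0$ be the group of all $\eta\in\Xi$ with $\dv r_\eta=0$. The linear map $\eta\mapsto H'_\eta$ takes its values in the lattice $\NS(B')$, so its kernel on $\Xi_0\otimes\RR$ is $\Xic\otimes\RR$. By Lemma \ref{lem:cst} (1), the map $\eta\mapsto H^\times_\eta$ vanishes on this kernel. Hence
\begin{equation}\label{eq:domination}
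\|H^\times_\eta\|\leq c\,\|H'_\eta\|\qquad\text{for all }\eta\in\Xi_0 .
\end{equation}

Since $H_\chi$ vanishes on the hyperplane $\varphi=0$, there is a complex linear form $\psi=\psi'+\psi_0$ such that
\[
H_\chi(z,w)=\varphi(z)\overline{\psi(w)}+\psi(z)\overline{\varphi(w)} .
\]
The degree of $b^*L_\chi$ on $\oC$ is $2\,\mathrm{Re}\langle\varphi',\psi'\rangle$, and it is zero. Adding to $\psi$ a purely imaginary multiple of $\varphi$ does not change $H_\chi$. We may therefore assume that $\langle\varphi',\psi'\rangle=0$. Then
\[
\|H'_\chi\|^2=2\|\varphi'\|^2\|\psi'\|^2,\qquad
\|H^\times_\chi\|^2=\|\varphi'\|^2\|\psi_0\|^2+\|\psi'\|^2\|\varphi_0\|^2 .
\]
As $\chi\notin\Xic$, we have $\psi'\neq0$. So \eqref{eq:domination} gives $\|\varphi_0\|\leq c\|\varphi'\|$. From $\varphi'b'(x)=-\varphi_0b_0$ we obtain for the N\'eron-Tate height
\[
\hat h(\varphi'b'(x))\leq c\|\varphi_0\|^2\leq c\|\varphi'\|^2 .
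\]

We conclude by the argument of Demjanenko and Manin \cite[\S 5.2]{Se}. When $h(x)\to\infty$, the quadratic form $\alpha\mapsto\hat h(\alpha b'(x))/h(x)$ on $\Hom(B',E)$ tends to a positive multiple of $\deg(\alpha b')$, that is, of $\|\alpha\|^2$. Thus $\hat h(\varphi'b'(x))\geq c^{-1}\|\varphi'\|^2h(x)$ once $h(x)\geq c$. Since $\varphi'\neq0$, the height of $x$ is bounded.
\end{proof}

\subsection{Characters with non-zero divisor}
Here we need a lower bound for linear forms in elliptic logarithms. For archimedean $v$ it follows from \cite[Th\'eor\`eme 2.1]{Da95}, applied to logarithms of the $\gamma_i$ and two periods. For finite $v$ it follows from the ultrametric case of \cite{Ga}, once fixed multiples of the $\gamma_i$ are expressed through points close to the origin and independent over $\End(E)$.

\medskip
\noindent\textbf{(Log)} \emph{Let $E$ be an elliptic curve over $K$, let $v$ be a place of $K$, and let $\gamma_1,\dots,\gamma_l\in E(K)$. There is a constant $c$ with the following property. If $a\in\ZZ^l$ and $\sum a_i\gamma_i=\exp_E(y)$ with $0<|y|_v<c^{-1}$, then $-\log|y|_v\leq c\,(\log3|a|)^c$.}

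\begin{lemma}\label{lem:repulsion}
In Case I, let $\sigma\in\Sigma$, let $\varphi\neq0$, and let $x\in C(\oQQ)$ satisfy $\varphi b(x)=0$. Then $\lambda_{\sigma,v}(x)\leq c\,(\log3|\varphi|)^c$ for every place $v$ of $K(x)$ above $S$.
\end{lemma}

\begin{proof}
Only finitely many places of $K$ lie above $S$. We fix one and work in the corresponding field $\CC_v$. Let $t\in K(C)$ be a local parameter at $\sigma$. We may assume that $x$ lies in a fixed small disc around $\sigma$, on which $\lambda_{\sigma,v}+\log|t|_v$ is bounded.

Write $\varphi=\sum a_i\epsilon_i$ in a $\ZZ$-basis of $\Hom(E^m,E)$. On the disc we have $\epsilon_ib-\epsilon_ib(\sigma)=\exp_E(g_i(t))$, with convergent series $g_i\in tK[[t]]$. Put $g=\sum a_ig_i$. Then $dg$ is the pull-back of an invariant differential by the non-constant map $\varphi b:\oC\to E$, so its order at $\sigma$ is bounded in terms of the genus. Thus $g=\gamma t^e+\cdots$, where $1\leq e\leq c$ and $\gamma\in K^\times$ has height at most $\log|\varphi|+c$. Liouville's inequality and the convergence of the $g_i$ give
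\[
|\gamma|_v\geq(3|\varphi|)^{-c},\qquad |g(t)-\gamma t^e|_v\leq c\,|\varphi|\,|t|_v^{e+1}.
\]
We may assume that $|t(x)|_v\leq(3|\varphi|)^{-c'}$ for a large constant $c'$, since otherwise the lemma holds. As $t(x)\neq0$, the number $y=g(t(x))$ then satisfies $0<|y|_v\leq c|\varphi|\,|t(x)|_v$. But
\[
\exp_E(y)=\varphi b(x)-\varphi b(\sigma)=-\sum a_i\,\epsilon_ib(\sigma),
\]
and the points $\epsilon_ib(\sigma)\in E(K)$ do not depend on $x$. So (Log) gives the result.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:height}]
In Case II the independent sections $b_1,\dots,b_m$ of a non-isotrivial elliptic scheme become dependent at $x$. Such points have bounded height, by Silverman's specialization theorem \cite[Theorem C]{Si}.

In Case I take $\varphi$ and $\chi$ from Lemma \ref{lem:small}. By Lemma \ref{lem:zerodiv} we may assume that $\ord_\sigma(r_\chi)\neq0$ for some $\sigma\in\Sigma$. By \eqref{eq:valmetric} all the $\ell_{\chi,v}(x)$ vanish. So \eqref{eq:good} forces $\lambda_{\sigma,v}(x)=0$ for every $v$ not above $S$. Now \eqref{eq:weil} and Lemma \ref{lem:repulsion} give
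\[
h\leq c\,(\log3|\varphi|)^c\leq c\,(\log 3Dh)^c .
\]
If $h\geq D$, this bounds $h$. If $h\leq D$, it gives the stated inequality.
\end{proof}

\section{Logarithms and monodromy action}\label{sec:log}

We keep the notations of Subsection \ref{sub:mixed}, and we allow $m=0$.

\subsection{Logarithms of a datum}
Over a simply connected open subset of $C(\CC)$ write $E=\CC/\Lambda$ with $\Lambda=\ZZ+\tau\ZZ$. Here $\tau$ is constant in Case I, and is a non-constant holomorphic function in Case II. The bundle $L_\chi$ is the quotient of $\CC^m\times\CC$ by the relations
\[
(z,\xi)\sim\big(z+\nu,\ \ee(a_\chi(\nu,z))\,\xi\big),\qquad \nu=\nu_1+\tau\nu_2,\quad\nu_1,\nu_2\in\ZZ^m,
\]
where
\begin{equation}\label{eq:factor}
a_\chi(\nu,z)=
\begin{cases}
\frac1{2\mathrm i}H_\chi(z,\nu)+\frac1{4\mathrm i}H_\chi(\nu,\nu)&\text{in Case I},\\[1mm]
-q_\chi(\nu_2)\,\tau-q_\chi(\nu_2,z)&\text{in Case II},
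\end{cases}
\end{equation}
and $q(y,z)=q(y+z)-q(y)-q(z)$. The first formula is the Appell-Humbert factor, whose semi-character is trivial for an even bundle. The second is the factor of Jacobi forms \cite[\S 1]{EZ}.

Choose a holomorphic logarithm $z=(z_1,\dots,z_m)$ of $b$. Then $r_\chi$ is represented by $(z,\ee(u_\chi))$, with holomorphic functions $u_\chi$ which we take additive in $\chi$. By Lemma \ref{lem:cst} (1), $u_\chi$ is constant for $\chi\in\Xic$. Let $u=(u_1,\dots,u_\rho)$ be the functions attached to a basis of a complement of $\Xic$ in $\Xi$, and put
\[
w=(z_1,\dots,z_{m'})\ \text{ in Case I},\qquad w=(\tau,z_1,\dots,z_m)\ \text{ in Case II}.
\]

\begin{lemma}\label{lem:analytic}
Suppose that $x$ satisfies \eqref{eq:relations}, and put $N=N(\varphi)$. Then there are $\mu\in\Lambda$ and $k\in\ZZ$ such that, with $\nu=\hat\varphi(\mu)\in\Lambda^m$,
\begin{equation}\label{eq:analytic}
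\varphi(z(x))-\mu=0,\qquad N^2u_\chi(x)+a_\chi(-\nu,Nz(x))-k=0 .
\end{equation}
\end{lemma}

\begin{proof}
The first equation expresses $\varphi b(x)=0$. Since $a_\chi$ is homogeneous of degree two in $(\nu,z)$, the vector $r_\chi^{[N]}$ is represented by $(Nz,\ee(N^2u_\chi))$. It is therefore also represented by
\[
\big(Nz-\nu,\ \ee(N^2u_\chi+a_\chi(-\nu,Nz))\big).
\]
At $x$ the first entry lies in the hyperplane $\varphi=0$. The factor \eqref{eq:factor} vanishes when both its arguments lie in this hyperplane, because $L_\chi$ is trivial on $B_\varphi$. So the coordinate $\xi$ is the rigidified trivialization on $B_\varphi$, and the second entry equals $\val_N(r_\chi(x))=1$.
\end{proof}

\subsection{Algebraic independence}
The next statement is of the type obtained by Andr\'e \cite{An} and, for semi-abelian surfaces, in \cite{BMPZ}. We derive the form that we need from the commutators of the monodromy.

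\begin{proposition}\label{prop:indep}
The components of $(w,u)$ are algebraically independent over $\CC$.
\end{proposition}

\begin{proof}
\emph{Case I.} Continuation along a loop of $C(\CC)$ replaces $(z,u_\chi)$ by $(z+\nu,\,u_\chi+a_\chi(\nu,z)+k(\chi))$, with $\nu\in\Lambda^{m'}\times\{0\}$ and $k\in\Hom(\Xi,\ZZ)$. The vectors $\nu$ so obtained form a subgroup of finite index of $\Lambda^{m'}$, since the Jacobian of $\oC$ maps onto $B'$.

A small loop around $\sigma\in\Sigma$ fixes $z$ and adds $\ord_\sigma(r_\chi)$ to $u_\chi$. The commutator of two loops fixes $z$ and adds $\pm\mathrm{Im}\,H_\chi(\nu,\nu')$ to $u_\chi$. The common kernel of these linear forms in $\chi$ is $\Xic$, by its definition. Hence the monodromy contains the translations of $u$ by a subgroup of finite index of $\ZZ^\rho$.

If a polynomial vanishes at $(w,u)$, each of its coefficients as a polynomial in $u$ must therefore vanish at $w$. It then vanishes at all the $w+\nu$, which are Zariski dense in $\CC^{m'}$. So it is zero.

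\emph{Case II.} Let $q=(q_1,\dots,q_\rho)$ be the quadratic forms attached to $u_1,\dots,u_\rho$. The transformations
\[
(\tau,z,u)\longmapsto\big(\tau,\ z+\nu_1+\tau\nu_2,\ u-q(\nu_2)\tau-q(\nu_2,z)+\kappa\big),\qquad\nu_1,\nu_2\in\CC^m,\ \kappa\in\CC^\rho,
\]
form a unipotent group $U$. It is normalized by $\SL_2(\CC)$, acting by
\[
(\tau,z,u)\longmapsto\Big(\frac{g_1\tau+g_2}{g_3\tau+g_4},\ \frac z{g_3\tau+g_4},\ u+\frac{g_3\,q(z)}{g_3\tau+g_4}\Big).
\]
This is the usual action of the Jacobi group $J=\SL_2(\CC)\ltimes U$. Two choices of $(\tau,z,u)$ differ by an element of $J$, so the monodromy acts through $J$. Let $W$ be the Zariski closure of the image of $(\tau,z,u)$. It is irreducible and dominates the $\tau$-line. Its stabilizer $J_W$ for this birational action is an algebraic subgroup of $J$ containing the monodromy. As $U$ is transitive on each fibre $\tau=\mathrm{const}$, it is enough to prove that $J_W=J$.

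Let $T=\CC^\rho=\Hom(\Xi/\Xic,\CC)$ be the central subgroup of translations of $u$. The group $J/T=\SL_2(\CC)\ltimes\CC^{2m}$ is perfect. We use Manin's theorem of the kernel in the form of \cite[Theorem 3]{An}: \emph{the monodromy of the periods and of the logarithms of $m$ independent sections of a non-isotrivial elliptic scheme is Zariski dense in $\SL_2(\CC)\ltimes\CC^{2m}$.} Thus $J_W$ maps onto $J/T$.

It follows that $J_W$ contains the commutators of $U$. These are the translations by the vectors $q(\nu_2',\nu_1)-q(\nu_2,\nu_1')$, and they generate the subspace $T_1=\Hom(\Xi/\Xi',\CC)$ of $T$. For $\chi\in\Xi'$ we have $q_\chi=0$, so every element of $J$ shifts $u_\chi$ by a constant. This gives a decomposition
\[
J/T_1=(J/T)\times\Hom(\Xi'/\Xic,\CC).
\]
A loop around $\sigma\in\Sigma$ has second component $\chi\mapsto\ord_\sigma(f_\chi)$, and these linear forms span the second factor. So $J_W/T_1$ maps onto both factors. One is perfect and the other is commutative, hence $J_W/T_1$ is the whole product.
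\end{proof}

\section{Counting the degeneracies}\label{sec:count}

\subsection{Points satisfying two relations}
A \emph{chart} is a holomorphic coordinate $t$ identifying an open subset of $\oC(\CC)$ with the disc $|t|<2$, which contains no point of $\Sigma$ except possibly its centre. Put $\DD=\{0<|t|\leq1\}$. A function on $\DD$ is \emph{logarithmic} if it has the form $a\log t+g(t)$, with $a\in\CC$, $g$ holomorphic for $|t|<2$, and the principal branch of the logarithm. Such functions are definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$, which admits analytic cell decomposition \cite{DM}.

We use the following case of \cite[Corollary 7.2]{HP}.

\medskip
\noindent\textbf{(Count)} \emph{Let $Y\subset\RR^l\times\RR^2$ be definable in $\RR_{\mathrm{an},\exp}$ and let $\varepsilon>0$. There is a constant $c_\varepsilon$ with the following property. Suppose that, for some $H\geq1$, more than $c_\varepsilon H^\varepsilon$ values of $t$ occur among the $(p,t)\in Y$ with $p\in\ZZ^l$ and $|p|\leq H$. Then there is a definable real analytic path $(p,t):(0,1)\to Y$ with $p$ semi-algebraic and $t$ non-constant.}

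\begin{lemma}\label{lem:count}
Let $w=(w_1,\dots,w_a)$ and $u=(u_1,\dots,u_\rho)$ be logarithmic functions, algebraically independent over $\CC$. Consider polynomials with complex coefficients
\[
F_1(p,W),\qquad F_2(p,W,U)=F_0(p,W)+\sum_{i=1}^\rho g_i(p)\,U_i .
\]
Call $p\in\RR^l$ admissible if $F_1(p,W)$ is a non-zero polynomial in $W$ and some $g_i(p)$ is non-zero. Then for every $\varepsilon>0$ and $H\geq1$, at most $c_\varepsilon H^\varepsilon$ points $t\in\DD$ satisfy
\[
F_1(p,w(t))=F_2(p,w(t),u(t))=0
\]
for some admissible $p\in\ZZ^l$ with $|p|\leq H$.
\end{lemma}

\begin{proof}
The solutions $(p,t)$ with $p$ real and admissible form a definable set. If the bound fails, (Count) gives a path in it. Restrict the path to an interval on which $t$ either avoids the cut of the logarithm or stays on it. All our functions are then real analytic along the path, and we work in the fraction field of the complex-valued real analytic functions on this interval.

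By the identity theorem, the $a+\rho$ components of $(w,u)$ remain algebraically independent over $\CC$ along the path. The field $k=\CC(p)$ has transcendence degree at most $1$. The first equation shows that $k(w)$ has transcendence degree at most $a-1$ over $k$. The second shows that $k(w,u)$ has transcendence degree at most $\rho-1$ over $k(w)$. Hence $a+\rho\leq a+\rho-1$, which is absurd.
\end{proof}

\subsection{Mixed degeneracies}

\begin{proof}[Proof of Proposition \ref{prop:mixed}]
Let $x\in\cX$. By Proposition \ref{prop:height} and Northcott's theorem it is enough to bound $D=D(x)$, so we suppose $D$ large. Then $h\leq D$, and Lemma \ref{lem:small} gives $\varphi$ and $\chi$ with $|\varphi|,|\chi|\leq D^c$. By \eqref{eq:weil}, the $D$ conjugates $x'\in C(\CC)$ of $x$ over $K$ satisfy
\begin{equation}\label{eq:conjugates}
\sum_{x'}\sum_{\sigma\in\Sigma}\lambda_{\sigma,\infty}(x')\leq c\,Dh .
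\end{equation}

In Case I we cover $\oC(\CC)$ by the unit discs of finitely many charts. On each of them $z$ is holomorphic, and $\ee(u_\chi)$ is a power of $t$ times a non-vanishing holomorphic function. So $w$ and $u$ are logarithmic, $z$ is bounded, and $|u_i(x')|\leq cDh$ by \eqref{eq:conjugates}.

In Case II the height is bounded. By \eqref{eq:conjugates}, at least $D/2$ conjugates lie in a fixed compact subset of $C(\CC)$. We cover it by the unit discs of finitely many charts centred in $C(\CC)$. On these, $\tau$, $z$ and $u$ are holomorphic and bounded, and $\mathrm{Im}\,\tau$ is bounded below.

In both cases one of our finitely many sets $\DD$ contains at least $D/c$ conjugates. Each of them satisfies \eqref{eq:analytic} for some $\mu,\nu,k$. Let $p$ be the vector of the integer coordinates of $(\varphi,\mu,\nu,N,\chi,k)$. The preceding bounds give $|p|\leq D^c$.

By \eqref{eq:factor}, the left-hand sides of \eqref{eq:analytic} are polynomials $F_1(p,w)$ and $F_2(p,w,u)$ as in Lemma \ref{lem:count}. They depend only on the chart. Here the functions $u_\chi$ with $\chi\in\Xic$, and in Case I also $\tau$ and $z_{m'+1},\dots,z_m$, enter as constant coefficients. The vector $p$ is admissible. Indeed $F_1(p,W)\neq0$ because $\varphi'\neq0$ in Case I and $\varphi\neq0$ in Case II. The coefficients of $u_1,\dots,u_\rho$ are $N^2$ times the coordinates of $\chi$ in $\Xi/\Xic$, and these are not all zero.

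By Proposition \ref{prop:indep} we may apply Lemma \ref{lem:count}. It gives $D/c\leq c_\varepsilon D^{c\varepsilon}$ for every $\varepsilon>0$, so $D$ is bounded.
\end{proof}

This completes the proof of Theorem \ref{thm:datum} and of Theorem \ref{thm:main} (1).

\subsection{Fibres with complex multiplication}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
After a base change and an isogeny, the datum of $M$ has $B=E^m$, where $E$ is a non-isotrivial pull-back of the Legendre family with semi-stable reduction on $\oC$. At an exceptional point $x$ the curve $E_x$ has complex multiplication. Barroero \cite{Ba} proved that \emph{independent sections of $E$ become linearly dependent over $\End(E_x)$ at only finitely many points $x$ where $E_x$ has complex multiplication.} So we may assume that $B(M_x)=B_x$. Then $\delta(M_x)<\delta(M)$ means that $f_\chi(x)$ is a root of unity for some $\chi\in\Xi'\setminus\Xi''$.

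Let $-d$ be the discriminant of $\End(E_x)$. Siegel's lower bound for class numbers gives $d\leq cD^3$. The invariant $j(E_x)$ is an algebraic integer whose conjugates have modulus at most $e^{\pi\sqrt d}+c$. Hence $h\leq c\sqrt d$, and it is enough to bound $D$, which we suppose large. By (Rel) we may choose $\chi\in\Xi'\setminus\Xi''$ with $f_\chi(x)=1$ and $|\chi|\leq D^c$. In particular $f_\chi$ is not constant.

Apply Section \ref{sec:log} to the datum with $m=0$ formed by the units $f_\eta$, $\eta\in\Xi'$. Cover $\oC(\CC)$ by the unit discs of finitely many charts. The $u_i$ are logarithmic on each of them. So is $\tau$ for a suitable basis of periods: it is holomorphic at a point of good reduction, and $\ee(\tau)$ is the Tate parameter at a point of multiplicative reduction. On each $\DD$, $\mathrm{Re}\,\tau$ is bounded and $\mathrm{Im}\,\tau$ is bounded below by a positive constant.

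Consequently, at a conjugate $x'\in\DD$ of $x$, the number $\tau(x')$ is a root of an integral quadratic polynomial $F_1$ of discriminant $-d$ with coefficients of size at most $cd$. Moreover $u_\chi(x')$ is an integer $k$, with $|k|\leq D^c$ by \eqref{eq:conjugates}. Lemma \ref{lem:count}, with $w=\tau$ and $F_2=u_\chi-k$, gives $D/c\leq c_\varepsilon D^{c\varepsilon}$ as before.
\end{proof}

\section{The conjectures of Zilber and Pink}\label{sec:ZP}

\subsection{Mixed Shimura varieties of 1-motives}
Let $\cM$ be a connected mixed Shimura variety which is a fine moduli space of 1-motives, with lattice of rank $n$, torus of dimension $s$, polarized abelian part of dimension $g$, and level structure. It projects onto a Siegel variety $\cA_g$.

The smallest special subvariety of $\cM$ through a 1-motive $M$ has dimension $d(M)=\dim(\mathfrak g/F^0\mathfrak g)$, where $\mathfrak g$ is the complex Lie algebra of $\MT(M)$ and $F$ is its Hodge filtration. The graded pieces of $\mathfrak g$ of weights $-1$ and $-2$ are the first homology groups of $B$ and of $Z(1)$. Therefore
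\begin{equation}\label{eq:special}
d(M)=d(A)+\delta(M),
\end{equation}
where $d(A)$ is the dimension of the smallest special subvariety of $\cA_g$ through $A$.

Let $C$ be an irreducible curve, and let $d$ be the dimension of the smallest special subvariety containing it. The Zilber-Pink conjecture for $C$ states that only finitely many of its points lie on special subvarieties of dimension at most $d-2$.

\begin{corollary}\label{cor:ZP}
The Zilber-Pink conjecture holds for an irreducible curve $C\subset\cM$ defined over $\oQQ$ in each of the following cases:
\begin{enumerate}
\item the image of $C$ in $\cA_g$ is a point;
\item $g=1$;
\item the image of $C$ in $\cA_g$ is a curve which satisfies the conjecture, and the smallest special subvariety containing this image has no special divisor.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $M$ be the universal 1-motive over the smooth locus of $C$. Then $d=d(A)+\delta(M)$, computed at the geometric generic point, and $d(M_x)=d$ at every non-algebraic point. We must show that $d(M_x)\geq d-1$ for all but finitely many $x\in C(\oQQ)$.

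If $d(A_x)=d(A)$, then $A_x$ has the generic Mumford-Tate group and $x$ is not exceptional. Theorem \ref{thm:main} (1) and \eqref{eq:special} settle these points. In case (1) there are no others. In case (3) the others have $d(A_x)\leq d(A)-2$, so they are finite in number by hypothesis. In case (2) we may assume that $A$ is not constant. The other points then have $d(A_x)=0$ and $d(A)=1$, and Theorem \ref{thm:main} (2) gives $d(M_x)=d-1$ for all but finitely many of them.
\end{proof}

\subsection{Semi-abelian schemes}
Let $G$ be an extension of $A$ by $\GG_m^s$ over $C$, let $R\in G(C)$, and let $M=[\ZZ\to G]$ be the 1-motive defined by $R$. Here $\Xi=\ZZ^s$ is the character group of the torus. A non-zero $\chi$ lies in $\Xi''$ exactly when the 1-motive defined by the section $\chi_*R$ of the push-out $\chi_*G$ has trivial torus $Z(1)$. We then call $\chi_*R$ a \emph{Ribet section}. This includes the deficient points of Jacquinot and Ribet \cite{JR}, as well as the degenerate ones coming from subgroups.

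\begin{corollary}\label{cor:Pink}
Assume that the multiples of the projection of $R$ are Zariski dense in $A$, and that no push-out of $R$ by a non-zero character is a Ribet section. Then there are only finitely many non-exceptional $x\in C(\oQQ)$ such that $R(x)$ lies in an algebraic subgroup of $G_x$ of codimension at least $2$. If $A$ is isotrivial, or isogenous to a power of an elliptic scheme, the word ``non-exceptional'' can be omitted.
\end{corollary}

\begin{proof}
Suppose that $NR(x)$, with $N\geq1$, lies in a connected subgroup $G'\subset G_x$, extension of an abelian variety $A'$ by a torus $T'$. By Theorem \ref{thm:main} it is enough to show that $\delta(M)-\delta(M_x)\geq\operatorname{codim}G'$. As $\delta$ is invariant under isogeny, we may take $N=1$.

The projection $B\to A$ is surjective and maps $B(M_x)$ into $A'$. So $B(M_x)$ has codimension at least $\dim A_x-\dim A'$ in $B_x$.

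Let $\chi$ be a character trivial on $T'$. The image of $G'$ in $\chi_*G_x$ is a splitting of this extension over $A'$, and it contains $\chi_*R(x)$. Hence $Q=\sum\chi_kQ_k(x)$ lies in the abelian variety $A'^\perp=\ker(A_x^*\to A'^*)$. The Poincar\'e bundle is trivial on $A'\times A'^\perp$, and its trivialization restricts on $A'\times\{Q\}$ to the unique splitting. Therefore $L_\chi$ is trivial on $B(M_x)$ and $r_\chi(x)$ is torsion on it. Since $\Xi''=0$ for $M$, the torus $Z(1)$ loses at least $s-\dim T'$ dimensions at $x$. The two losses add up to $\operatorname{codim}G'$.
\end{proof}

\section{Example: families of semi-elliptic surfaces}

Take $n=s=1$ and let $A=E$ be a non-isotrivial elliptic scheme, with $P$ and $Q$ linearly independent. For instance, $P$ and $Q$ may be the points with abscissae $2$ and $3$ on the Legendre curve, as in \cite{MZ}, and $R$ any algebraic lift of $P$ to the extension parametrized by $Q$. Then $B=E\times E^*$ and $Z(1)=\GG_m$, so $\delta(M)=3$ and $\dim\MT(M)=9$.

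The possible Mumford-Tate groups of a fibre are listed in \cite[\S 6]{BP}. By \eqref{eq:dimUR} their dimensions are as follows.
\[
\begin{array}{c|c|c|c}
(\dim B,\dim Z(1))&\delta(M_x)&E_x\text{ without CM}&E_x\text{ with CM}\\ \hline
(2,1)&3&\mathbf 9&\mathbf 7\\
(1,1)&2&\mathbf 7&5\\
(1,0)&1&6&4\\
(0,1)&1&5&3\\
(0,0)&0&4&2
\end{array}
\]
By Theorem \ref{thm:main}, only the three entries in bold can occur for infinitely many $x$. Thus $\dim\MT(M_x)$ equals $7$ or $9$ for all but finitely many $x\in C(\oQQ)$. Under Grothendieck's period conjecture, the same holds for the transcendence degree of the periods of $M_x$.

\end{document}
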